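\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\spe}{sp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
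\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Almost finiteness of integral analytic cohomology]{Almost finiteness of integral analytic cohomology for smooth rigid spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a smooth proper rigid space $X$ over a complete algebraically closed field $C$ of residue characteristic $p>0$, we prove that the groups $\rH^i(X,\cO^+)$, computed in the analytic topology, are almost finitely generated over $\cO_C$. This consequence of the semistable reduction conjecture is obtained unconditionally, in every dimension and for every $p$. The same finiteness holds for the higher direct images of $\cO^+$ on any formal model of a smooth rigid space. The proof rests on a weak form of local uniformization after an extension with arbitrarily small wild ramification.
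\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a rigid analytic space over a complete algebraically closed field $C$ of residue characteristic $p>0$. By the theorems of Tate and Kiehl, the higher cohomology of $\cO$ vanishes when $X$ is affinoid and is finite-dimensional when $X$ is proper. The subsheaf $\cO^+\subset\cO$ of functions bounded by one provides an integral structure. In the \'etale topology this structure is well understood when $C$ has characteristic zero. Scholze \cite{Sch13} proved that $\rH^i_{\text{\'et}}(X,\cO^+/p)$ is almost finitely generated for $X$ smooth and proper, and Zavyalov \cite{Zav} proved the corresponding local statement on formal models.

The analytic topology poses a problem of a different kind, which belongs to birational geometry. If $X$ is quasi-compact and separated, then
\begin{equation}\label{eq:colim}
\rH^i(X,\cO^+)=\varinjlim_{\fX}\rH^i(\fX,\cO_\fX),
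\end{equation}
where $\fX$ runs over the formal models of $X$, see \cite[Chapter II]{FK18}. Blowing up a singular model can create new classes, and one expects the process to stop once the singularities have been resolved. This leads to the following basic question.

\begin{question}\label{q:main}
Let $X$ be smooth and proper. Which finiteness properties does the $\cO_C$-module $M=\rH^i(X,\cO^+)$ have?
\end{question}

There are three natural answers to aim for, each stronger than the one before. Write $\fm\subset\cO_C$ for the maximal ideal.
\begin{enumerate}
\item[(a)] For \emph{some} nonzero $\eps\in\fm$, the module $\eps M$ lies in a finitely generated submodule of $M$.
\item[(b)] This holds for \emph{every} $\eps\in\fm$. One then calls $M$ \emph{almost finitely generated}.
\item[(c)] The module $M$ is finitely generated.
\end{enumerate}

The study of these groups goes back to Bartenwerfer and van der Put. Bartenwerfer \cite{Bar79} showed that on a smooth affinoid the higher cohomology of $\cO^+$ is killed by one nonzero scalar, which gives (a). On a polydisc it is killed by all of $\fm$ \cite{Bar82,vdP82}. Van der Put's method yields (b) whenever $X$ has a strictly semistable model, but the existence of such models is open. See \cite{KST20} for a modern treatment of these results, and \cite{PS26} for recent work on resolution of singularities in large characteristic. The \'etale theorems give direct information only in degrees $i\le1$, where analytic cohomology injects into \'etale cohomology.

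We prove (b) in full, together with its local version.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth rigid space over $C$ and let $i\ge0$.
\begin{enumerate}
\item If $X$ has an affine formal model $\Spf A$, then $\rH^i(X,\cO^+)$ is an almost finitely generated $A$-module.
\item If $X$ is proper, then $\rH^i(X,\cO^+)$ is an almost finitely generated $\cO_C$-module.
\end{enumerate}
\end{theorem}

Thus for each $\eps\in\fm$ a single model in \eqref{eq:colim} accounts for all classes up to multiplication by $\eps$. We do not prove (c): our model depends on $\eps$.

The difficulty lies in wild ramification. Temkin \cite{Tem17} showed that $X$ has an \'etale cover $g\colon Y\to X$ with semistable reduction. Returning from $Y$ to $X$ by the trace multiplies classes by the different of $g$. This is a fixed loss, so it cannot give more than (a). Descent by finiteness of $g_*\cO^+$ is not available either, because this sheaf need not be locally almost finitely generated over $\cO^+$ (Example~\ref{ex:kummer}). For primes $\ell\neq p$ the analogous loss is avoided by Gabber's alterations of degree prime to $\ell$ \cite{ILO14}. The next theorem serves as a substitute at $\ell=p$. The different $\delta\in(0,1]$ is recalled in Definition~\ref{def:different}; it equals $1$ for tame extensions.

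\begin{theorem}\label{thm:unif}
Let $X$ be a smooth rigid space over $C$, let $x\in X$ and let $\eps\in\fm$. There are an \'etale morphism $g\colon X'\to X$ and a point $x'$ over $x$ such that
\begin{enumerate}
\item $\delta(\cH(x')/\cH(x))>|\eps|$;
\item $g$ factors through the generic fibre of a semistable chart.
\end{enumerate}
\end{theorem}

The chart may have larger dimension than $X$, which is harmless for cohomology. To construct it we start from Temkin's cover and move the induced embedding of completed residue fields by a small amount, so that its different comes close to $1$ (Lemma~\ref{lem:move}). Gabber and Ramero proved that valuation rings over $\cO_C$ have flat cotangent complex. From this we deduce that the moved embedding still factors through a semistable chart, once enough variables are adjoined (Lemma~\ref{lem:lift}). The trace then shows that each point has one neighbourhood on which $\eps$ kills all higher cohomology classes of $X$ (Proposition~\ref{prop:acyclic}). Theorem~\ref{thm:main} follows by induction on $i$.

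In characteristic zero we can also say exactly what happens for singular varieties. Let $\underline\Omega^0_X$ be the zeroth Du Bois complex.

\begin{corollary}\label{cor:DB}
Assume that $C$ has characteristic zero, and let $X$ be a proper algebraic variety over $C$. All the modules $\rH^i(X^{\rm an},\cO^+/p)$ are almost finitely generated. The modules $\rH^i(X^{\rm an},\cO^+)$ are almost finitely generated for all $i$ if and only if $\rH^*(X,\cO)\to\rH^*(X,\underline\Omega^0_X)$ is bijective.
\end{corollary}

The last condition holds when $X$ has Du Bois singularities, and in particular when it has rational singularities \cite{Kov99}.

\subsection*{Notation and conventions}

The field $C$ is nontrivially valued and may have characteristic $0$ or $p$. We fix a nonzero $\varpi\in\fm$. Rigid spaces are adic spaces locally of finite type over $\Spa(C,\cO_C)$ \cite{Hub96}, and their points may have any rank. Cohomology is analytic.

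The completed residue field $\cH(x)$ carries its real absolute value. Its closed and open unit balls satisfy $\cH(x)^{\circ\circ}\subset\cH(x)^+\subset\cH(x)^\circ$, where $\cH(x)^+$ is the valuation ring of $x$. We put $\cO^{++}=\fm\cO^+=\fm\otimes_{\cO_C}\cO^+$.

Formal schemes are quasi-compact, separated, flat and topologically of finite type over $\cO_C$. We write $\spe\colon\fX_\eta\to\fX$ for specialization. We use Raynaud's theory of admissible blow-ups and the finiteness and comparison theorems for coherent cohomology from \cite{BL93,FK18}. A \emph{semistable chart} is an affine formal scheme $\Spf B$ which is \'etale over
\[
\Spf\cO_C\langle t_0,\dots,t_m\rangle/(t_0\cdots t_l-a),\qquad 0\le l\le m,\quad 0\ne a\in\cO_C.
\]
The functions $t_1,\dots,t_m$ are \'etale coordinates on its generic fibre. Its special fibre is reduced, so $B$ is the ring of global sections of $\cO^+$.

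\section{Differents and semistable charts}

\begin{definition}\label{def:different}
Let $F'/F$ be a finite separable extension of complete valued fields over $C$. Its {\sf different} is
\[
\delta(F'/F)=\sup_{0\ne a\in F'}|\Tr_{F'/F}(a)|/|a|.
\]
\end{definition}

Since $|C^\times|$ is dense, this is the absolute value of the usual different, and the trace maps the open unit ball onto the open ball of radius $\delta$. Hence $\delta$ is multiplicative in towers. It is at most $1$, with equality for unramified extensions.

We use two results of Gabber and Ramero.

\begin{theorem}[{\cite[\S\S6.3, 6.5]{GR03}}]\label{thm:GR}\leavevmode
\begin{enumerate}
\item Let $\cO_C\subset V$ be an extension of valuation rings, with $V$ of any rank. Then $\LL_{V/\cO_C}\simeq\Omega_{V/\cO_C}$, and this module is torsion-free, hence flat.
\item Let $F'/F$ be as in Definition~\ref{def:different}. If $\Omega_{F'^\circ/F^\circ}$ is a subquotient of the cokernel of a square matrix $M$ over $F'^\circ$, then $\delta(F'/F)\ge|\det M|$.
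\end{enumerate}
\end{theorem}

Part (2) combines two facts: the different is the zeroth Fitting invariant of $\Omega_{F'^\circ/F^\circ}$, and this invariant is multiplicative in exact sequences. See also \cite[\S\S2.6, 5.2]{Tem16}, where it is called the content.

Our first lemma turns part (1) into a lifting property. Arguments of this type are familiar from N\'eron--Popescu desingularization.

\begin{lemma}\label{lem:lift}
Let $\Lambda\to V$ be a ring map whose cotangent complex is a flat module in degree zero. Let $A\to V$ be a map from a finitely presented $\Lambda$-algebra, and let $m\ge1$. There is a factorization $A\to A'\to V$, with $A'$ finitely presented over $\Lambda$, with the following property. For every $\Lambda$-algebra $R$, every ideal $J$ with $J^m=0$ and every $\Lambda$-map $A'\to R/J$, the composite $A\to R/J$ lifts to $R$.
\end{lemma}

\begin{proof}
Suppose first that $m=2$. Write $V=P/I$ with $P$ a polynomial ring over $\Lambda$. The obstruction to lifting $A\to V$ to $P/I^2$ is the composite
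\[
\LL_{A/\Lambda}\otimes^{\mathbf L}_AV\longrightarrow\LL_{V/\Lambda}=\Omega_{V/\Lambda}\longrightarrow I/I^2[1],
\]
see \cite[III.2]{Ill71}. The first arrow factors through the finitely presented module $\Omega_{A/\Lambda}\otimes_AV$. By Lazard's theorem it therefore factors through a finite free module, so the obstruction vanishes.

The lift $A\to P/I^2$ factors through $P_0/I_0^2$ for a polynomial subring $P_0\subset P$ in finitely many variables and a finitely generated ideal $I_0\subset I\cap P_0$. Put $A'=P_0/I_0$. A map $A'\to R/J$ lifts to a map $P_0\to R$, which kills $I_0^2$. Composing with $A\to P_0/I_0^2$ gives the required lift.

In general, repeat this construction to get $A=A_1\to A_2\to\dots\to A_m=A'$. A map $A_m\to R/J$ gives successively maps $A_{m-k}\to R/J^{k+1}$ for $1\le k<m$.
\end{proof}

The next lemma reduces the ramification. Its prototype is the classical deformation of $z\mapsto z^p$ to $z\mapsto z^p+cz$, used for instance in \cite{Kuh10} to study defect extensions. The point is that the loss depends only on $\dim X$, and not on the degree of the extension.

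\begin{lemma}\label{lem:move}
Let $x$ be a point of a smooth rigid space of dimension $n$, and put $L=\cH(x)$. Let $j\colon L\to L'$ be a finite separable extension and let $0\neq\gamma\in\fm$. There is a $C$-embedding $\iota\colon L\to L'$ such that
\begin{enumerate}
\item $|\iota(f)-j(f)|\le|\gamma|^2|f|$ for all $f\in L$;
\item $L'$ is finite and separable over $\iota(L)$, and $\delta(L'/\iota(L))\ge|\gamma|^{4n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: coordinates.}
Let $\widehat\Omega$ be the $\varpi$-adic completion of $\Omega_{L^\circ/\cO_C}$. It is torsion-free by Theorem~\ref{thm:GR}(1). Hence it is a bounded open submodule of the Banach space $E=\widehat\Omega[1/\varpi]$. The derivation $d\colon L\to E$ is continuous and its image spans a dense subspace. The differentials of analytic functions near $x$ lie in the span of the differentials of $n$ \'etale coordinates. Their values are dense in $L$, and finite-dimensional subspaces are closed. So $r=\dim E\le n$.

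Choose $y_1,\dots,y_r\in L^\circ$ for which the norm of $dy_1\wedge\dots\wedge dy_r$ exceeds $|\gamma|$ times its supremum over all such tuples. By Cramer's rule, $\gamma\,df\in\bigoplus L^\circ dy_i$ for all $f\in L^\circ$. Therefore
\begin{equation}\label{eq:y}
\gamma\widehat\Omega\subset\bigoplus_{i=1}^rL^\circ dy_i\subset\widehat\Omega.
\end{equation}
Define $\widehat\Omega'\subset E'$ in the same way for $L'$. As $j$ is separable, the $dj(y_i)$ span $E'$, so $r'=\dim E'\le r$. Choose likewise $z_1,\dots,z_{r'}\in L'^\circ$ with
\begin{equation}\label{eq:z}
\gamma\widehat\Omega'\subset\bigoplus_{i=1}^{r'}L'^\circ dz_i\subset\widehat\Omega',
\end{equation}
and put $z_i=0$ for $r'<i\le r$.

Write $dj(y_i)=\sum_kM_{ik}\,dz_k$ for $i\le r'$. The determinant of $M+\lambda\gamma^3$ is a product of $r'$ factors $\mu+\lambda\gamma^3$. For $\lambda\in\cO_C$ outside one residue class, such a factor has absolute value at least $|\gamma|^3$. So we can fix $\lambda\in\cO_C$ with
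\begin{equation}\label{eq:det}
|\det(M+\lambda\gamma^3)|\ge|\gamma|^{3r'}.
\end{equation}

\emph{Step 2: construction of $\iota$.}
Let $D=\cO_C[Y_1,\dots,Y_r]$. Make $L^\circ$ a $D$-algebra by $Y_i\mapsto y_i$. Make $R=L'^\circ$ a $D$-algebra by
\[
Y_i\longmapsto j(y_i)+\lambda\gamma^3z_i.
\]
Then $j$ induces a $D$-map $\phi_3\colon L^\circ\to R/\gamma^3$.

By Theorem~\ref{thm:GR}(1), $\LL_{L^\circ/D}$ is the cone of $(L^\circ)^r\to\Omega_{L^\circ/\cO_C}$. Its derived reduction modulo $\gamma^2$ agrees with that of $\widehat\Omega/\bigoplus L^\circ dy_i$, a module killed by $\gamma$ by \eqref{eq:y}. Thus $\gamma$ kills $\Ext^1(\LL_{L^\circ/D},N)$ for every $L^\circ/\gamma^2$-module $N$.

Suppose that a $D$-map $\phi_k\colon L^\circ\to R/\gamma^k$ is given, with $k\ge3$. Consider the square-zero extensions
\[
R/\gamma^{k+2}\to R/\gamma^k\qquad\text{and}\qquad R/\gamma^{k+1}\to R/\gamma^{k-1}.
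\]
Both kernels are isomorphic to $R/\gamma^2$. Reduction maps the first extension to the second and acts on the kernels as multiplication by $\gamma$. So the obstruction to lifting $\phi_k\bmod\gamma^{k-1}$ through the second extension is a multiple of $\gamma$, and it vanishes. We obtain a $D$-map $\phi_{k+1}\colon L^\circ\to R/\gamma^{k+1}$ congruent to $\phi_k$ modulo $\gamma^{k-1}$.

The $\phi_k$ converge to a $D$-map $\iota\colon L^\circ\to R$ congruent to $j$ modulo $\gamma^2$. Inverting $\varpi$ and scaling by elements of $C$ gives (1). In particular $\iota$ is isometric.

\emph{Step 3: the different.}
Choose a basis $(e_a)$ of $L'$ over $j(L)$ such that
\[
\Big|\sum j(f_a)e_a\Big|\ge|\gamma|\max_a|f_a||e_a|\qquad\text{for all }f_a\in L.
\]
Such bases exist in every finite-dimensional normed space over a complete field. By (1), the $C$-linear operator $\sum j(f_a)e_a\mapsto\sum\iota(f_a)e_a$ differs from the identity by an operator of norm at most $|\gamma|$. It is therefore bijective, so $L'$ is finite over $\iota(L)$.

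An $\iota(L)$-derivation of $L'$ is then continuous, and it kills the $\iota(y_i)$. By \eqref{eq:det} the $d\iota(y_i)$ span $E'$, so the derivation is zero. Hence $L'/\iota(L)$ is separable.

It follows that a nonzero scalar kills $\Omega_{L'^\circ/\iota(L^\circ)}$, because $L'^\circ$ lies in a scalar multiple of the order generated by an integral primitive element. This module is thus a quotient of $\widehat\Omega'/\sum_{i\le r'}L'^\circ d\iota(y_i)$. By \eqref{eq:z} the latter is contained in
\[
\Big(\bigoplus_{i\le r'}L'^\circ\,\gamma^{-1}dz_i\Big)\Big/\sum_{i\le r'}L'^\circ d\iota(y_i),
\]
which is presented by the matrix $\gamma(M+\lambda\gamma^3)$. Theorem~\ref{thm:GR}(2) and \eqref{eq:det} give $\delta(L'/\iota(L))\ge|\gamma|^{4r'}\ge|\gamma|^{4n}$.
\end{proof}

We also need Temkin's altered local uniformization.

\begin{theorem}[\cite{Tem17}]\label{thm:Temkin}
Let $U$ be a smooth affinoid over $C$. There are finitely many semistable charts $\fY_a$ and \'etale maps $(\fY_a)_\eta\to U$ whose images cover $U$.
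\end{theorem}

The result is stated in \cite{Tem17} for Berkovich spaces. The union of the images is a quasi-compact open set containing every classical point, so it also contains all points of higher rank.

\begin{proof}[Proof of Theorem~\ref{thm:unif}]
The order of the choices matters. We fix the size of the perturbation first, then the cover, and only then the perturbation itself.

\emph{Step 1: equations.}
After shrinking $X$ we may assume that it is affinoid, with ring $C\langle T_1,\dots,T_{e+n}\rangle/(f_1,\dots,f_e)$, and that $\Delta=\det(\partial f_i/\partial T_k)_{i,k\le e}$ is invertible on $X$ \cite[\S\S1.6, 1.7]{Hub96}. So $T_{e+1},\dots,T_{e+n}$ are \'etale coordinates. We take the $f_i$ in $\cO_C\langle T\rangle$ and choose $c\ge0$ with
\begin{equation}\label{eq:jac}
\varpi^c\in(\Delta,f_1,\dots,f_e)\subset\cO_C\langle T\rangle.
\end{equation}
Put $N=2c+1$, $\Lambda=\cO_C/\varpi^N$ and $A=\Lambda[T]/(f_1,\dots,f_e)$. Choose $\gamma\in\fm$ dividing $\varpi$ with $|\gamma|^{4n}>|\eps|$, and choose $m$ such that $\varpi^N$ divides $\gamma^m$.

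\emph{Step 2: the cover and the embedding.}
Let $L=\cH(x)$ and $V=\cH(x)^+$. By Theorem~\ref{thm:GR}(1) and flatness of $V$ over $\cO_C$, Lemma~\ref{lem:lift} applies to $A\to V/\varpi^N$ and $m$. Let $A'$ be the resulting algebra.

The ring $V/\gamma$ is the colimit of the rings $\cO^+(U)/\gamma$ over the affinoid neighbourhoods $U$ of $x$. Hence $A'\to V/\gamma$ factors through one of them. Apply Theorem~\ref{thm:Temkin} to this $U$. We get a semistable chart $\fY=\Spf B$ and a point $y\in\fY_\eta$ over $x$. Put $L'=\cH(y)$ and $V'=\cH(y)^+$, and let $j\colon L\to L'$ be the induced finite separable extension. We have a map $A'\to B/\gamma$ whose composite with $B/\gamma\to V'/\gamma$ is induced by $j$.

Take $\iota\colon L\to L'$ from Lemma~\ref{lem:move}. Since $\gamma^2L'^\circ\subset\gamma V'$, we have $\iota^{-1}(V')=V$, and $\iota\equiv j$ modulo $\gamma V'$ on $V$.

\emph{Step 3: an approximate map.}
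Let $P$ be a polynomial ring over $B$, in infinitely many variables, with a surjection $P\to V'$ extending $B\to V'$. The map
\[
P/\varpi^N\longrightarrow P/\gamma\times_{V'/\gamma}V'/\varpi^N
\]
is surjective. Its kernel is contained in $\gamma P/\varpi^N$, so its $m$-th power is zero. By Step 2, the two maps
\[
A'\to B/\gamma\to P/\gamma,\qquad A'\to V/\varpi^N\xrightarrow{\iota}V'/\varpi^N
\]
define a map from $A'$ to the fibre product. By the choice of $A'$, its restriction to $A$ lifts to $P/\varpi^N$.

We obtain $a=(a_1,\dots,a_{e+n})$ in $P$ with $f_i(a)\equiv0$ modulo $\varpi^N$. After changing the $a_k$ by multiples of $\varpi^N$, their images in $V'$ are exactly $\iota(T_k(x))$.

\emph{Step 4: the chart.}
Only a finite set $h$ of variables occurs in the $a_k$. Introduce $n$ further variables $h'_1,\dots,h'_n$, send them to $0\in V'$, and replace $a_{e+k}$ by $a_{e+k}+\varpi^Nh'_k$. Then $\Spf B\langle h,h'\rangle$ is a semistable chart. Call its generic fibre $S$. The map $B\langle h,h'\rangle\to V'$ is a point $s\in S(L',V')$.

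We now apply Newton's method in the first $e$ coordinates, as in \cite{Elk73}. Suppose that $f(a)\equiv0$ modulo $\varpi^{N'}$ with $N'\ge2c+1$. By \eqref{eq:jac}, $\Delta(a)$ divides $\varpi^c$. The Newton correction is therefore divisible by $\varpi^{N'-c}$, and the new error is divisible by $\varpi^{2N'-2c}$, hence by $\varpi^{N'+1}$. The process converges to an exact solution in $B\langle h,h'\rangle$, that is, to a morphism $\Psi\colon S\to X$. Every correction maps to zero in $V'$, because $f(a)$ does. Thus $\Psi(s)$ is the $(L',V')$-point of $X$ given by $x$ and $\iota$.

Let $\tau\colon S\to\bA^d$ consist of \'etale coordinates on $\fY_\eta$ together with the variables $h$. The pullbacks $\Psi^*T_{e+k}$ have Jacobian matrix $\varpi^N\cdot\mathrm{id}$ with respect to $h'$. Hence $(\Psi,\tau)\colon S\to X\times\bA^d$ is \'etale.

\emph{Step 5: spreading out.}
By Krasner's lemma, $L'/\iota(L)$ is defined by a separable polynomial whose coefficients are functions near $x$. This gives an \'etale map $X_1\to X$ and a point $x_1$ over $x$ with $(\cH(x_1),\cH(x_1)^+)=(L',V')$, the map from $L$ being $\iota$.

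After shrinking $X_1$, choose $\tau_1\colon X_1\to\bA^d$ with $\tau_1(x_1)$ close to $\tau(s)$. By the inverse function theorem over $L'$, the point $(\Psi(s),\tau_1(x_1))$ lifts to an $L'$-point $s_1$ of $S$ close to $s$. If the approximation is good enough, then $s_1\equiv s$ modulo $\varpi$, so $s_1$ is again an $(L',V')$-point.

Put $X'=X_1\times_{X\times\bA^d}S$. This space is \'etale over $X$, and its map to $X$ factors through $S$. The pair $(x_1,s_1)$ defines a point $x'$ with $\cH(x')=L'$. Finally $\delta(\cH(x')/\cH(x))\ge|\gamma|^{4n}>|\eps|$.
\end{proof}

\section{Almost acyclic neighbourhoods and finiteness of $\rH^*(X,\cO^+)$}

Each class of positive degree dies near a given point. Finiteness requires a neighbourhood that works for all classes at once.

\begin{definition}\label{def:acyclic}
We say that $X$ is {\sf almost acyclic at $x\in X$} if for every $\eps\in\fm$ there is an open neighbourhood $U$ of $x$ such that $\eps\xi|_U=0$ for all $i>0$ and all $\xi\in\rH^i(X,\cO^{++})$.
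\end{definition}

\begin{proposition}\label{prop:acyclic}
A smooth rigid space over $C$ is almost acyclic at every point.
\end{proposition}

We first collect some standard facts. On a quasi-compact separated space we have $\rH^i(\cO^{++})=\fm\otimes\rH^i(\cO^+)$. The sheaf $\cQ=\cO/\cO^{++}$ has stalk $\cH(x)/\cH(x)^{\circ\circ}$ at $x$. It is therefore overconvergent, and its restriction to a fibre or to a closed subspace is the sheaf $\cQ$ of that space. For a morphism $q\colon Y'\to Y$ of quasi-compact separated spaces, the base change theorem for overconvergent sheaves \cite{vdP82}, \cite[\S\S2.4, 2.7]{dJvdP96} gives
\begin{equation}\label{eq:BC}
(\mathrm R^iq_*\cQ)_y=\rH^i(Y'_y,\cQ),
\end{equation}
where $Y'_y$ is the fibre, regarded as a rigid space over $\cH(y)$.

\begin{lemma}\label{lem:etale}
Let $\fW=\Spf B\to\fX=\Spf A$ be \'etale. Every admissible blow-up of $\fW$ is dominated by the pullback of an admissible blow-up of $\fX$. For $i>0$ we have
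\[
\rH^i(\fW_\eta,\cO^+)=\rH^i(\fX_\eta,\cO^+)\otimes_AB,
\]
and the same holds for $\cO^{++}$.
\end{lemma}

\begin{proof}
Let $I\subset B$ be a finitely generated ideal containing $\varpi^c$, and let $x\in\fX_\eta$. The algebra $B\otimes_A\cH(x)^+/\varpi^{c+1}$ lifts to an \'etale $\cH(x)^+$-algebra, whose local rings are valuation rings. So $I$ becomes locally principal in it.

Now $\cH(x)^+/\varpi^{c+1}$ is the colimit of the rings $\cO_{\fX',\spe(x)}/\varpi^{c+1}$ over the admissible blow-ups $\fX'$ of $\fX$. By finite presentation and quasi-compactness of $\fX_\eta$, there is one $\fX'$ such that $I$ is locally principal modulo $\varpi^{c+1}$ on $\fW\times_\fX\fX'$. Since $\varpi^{c+1}\in\varpi I$, Nakayama's lemma shows that $I$ is invertible there. This proves the first assertion. The second follows from \eqref{eq:colim} and flat base change for coherent cohomology.
\end{proof}

The next statement is essentially due to van der Put. We deduce it from the case of a disc.

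\begin{lemma}\label{lem:chart}
If $S$ is the generic fibre of a semistable chart, then $\rH^{>0}(S,\cO^{++})=0$.
\end{lemma}

\begin{proof}
Call an affinoid $Y$ \emph{acyclic} if $\rH^{>0}(Y,\cO^{++})=0$. By Tate's theorem this means that $\rH^{>0}(Y,\cQ)=0$ and that $\cO(Y)\to\cQ(Y)$ is onto.

The closed unit disc over any complete extension of $C$ is acyclic \cite{Bar82,vdP82}. So is an annulus $\{|b|\le|u|\le1\}$. Indeed it is the intersection of two discs covering $\mathbb P^1$, and curves have no cohomology above degree one \cite[\S2.5]{dJvdP96}, so we may apply Mayer--Vietoris.

Let $Y$ be an acyclic affinoid. Let $q\colon Y'\to Y$ be either the relative unit disc, or the relative annulus $\{uv=b,\ |u|\le1,\ |v|\le1\}$ for a nowhere vanishing $b\in\cO^+(Y)$. The monomials $u^k$, together with the $v^k$ for $k>0$ in the second case, form an orthonormal basis on each fibre. By \eqref{eq:BC} and the previous paragraph, they define an isomorphism $\bigoplus\cQ\to\bR q_*\cQ$. Cohomology on $Y$ commutes with direct sums, so $Y'$ is acyclic.

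The space $\{t_0\cdots t_l=a\}$ is the relative annulus $t_0t_l=t'$ over $\{t't_1\cdots t_{l-1}=a\}$. Hence the generic fibre of the standard chart is built from a point by these two operations, and it is acyclic. Lemma~\ref{lem:etale} gives the general case.
\end{proof}

\begin{lemma}\label{lem:trace}
Let $g\colon X'\to X$ be \'etale, let $x=g(x')$, and suppose that $\delta(\cH(x')/\cH(x))>|\eps|$. There is an open neighbourhood $U$ of $x$ such that $\eps\xi|_U=0$ for all $i>0$ and all $\xi\in\rH^i(X,\cO^{++})$ with $g^*\xi=0$.
\end{lemma}

\begin{proof}
Suppose first that $g$ is finite and $X$ is affinoid. The fibre of $g$ over $\cH(x)$ corresponds to a finite product of fields $\prod F_k$, with $F_1=\cH(x')$. The stalk $(g_*\cO)_x$ has dense image in this product. The same is true at every point of $X$. By \eqref{eq:BC}, the map $g_*\cO\to g_*\cQ$ is onto and $\mathrm R^{>0}g_*\cQ=0$. Therefore $\mathrm R^{>0}g_*\cO^{++}=0$, and any $\xi$ with $g^*\xi=0$ dies in $\rH^i(X,g_*\cO^{++})$.

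Choose $a_1\in F_1$ with $|a_1|<1$ and $|\Tr a_1|>|\eps|$. Approximate $(a_1,0,\dots,0)$ by an element $a\in(g_*\cO)_x$. On a neighbourhood $U$ of $x$ we then have $a\in\cO^+(g^{-1}U)$ and $\eps/\Tr(a)\in\cO^+(U)$. Over $U$ the composite
\[
\cO^{++}\longrightarrow g_*\cO^{++}\xrightarrow{\ f\,\mapsto\,\eps\Tr(af)/\Tr(a)\ }\cO^{++}
\]
is multiplication by $\eps$. This settles the finite case.

In general we may shrink $X$ and $X'$ and choose a flat, hence quasi-finite, formal model $\fX'\to\fX$ of $g$ with $\fX$ affine \cite[II, \S5]{BL93}. We use the \'etale local structure of quasi-finite maps, applied modulo $\varpi$. It gives an affine \'etale $\fW\to\fX$ and an open $\fW'\subset\fX'\times_\fX\fW$ which is finite over $\fW$ and whose image in $\fX'$ contains $\spe(x')$.

As $\fW'\to\fX'$ is \'etale, there is a point $w'\in\fW'_\eta$ over $x'$, and $\cH(w')/\cH(x')$ is unramified. Let $w\in\fW_\eta$ be the image of $w'$. Then
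\[
\delta(\cH(w')/\cH(w))\ge\delta(\cH(w')/\cH(x))=\delta(\cH(x')/\cH(x))>|\eps|.
\]
By the finite case, all the classes $\eps\xi$ die on one quasi-compact open neighbourhood $W_1$ of $w$.

By Lemma~\ref{lem:etale}, after blowing up $\fX$ and pulling back $\fW$, the set $W_1$ comes from an open subset of $\fW$. Shrink this subset to an affine neighbourhood $\fW_1$ of $\spe(w)$. Choose an affine neighbourhood $\fU$ of $\spe(x)$ inside the image of $\fW_1$. The map $\fW_1\times_\fX\fU\to\fU$ is affine, \'etale and surjective. By Lemma~\ref{lem:etale} and faithful flatness, pullback along it is injective on $\rH^i(\cO^{++})$. So $U=\fU_\eta$ has the required property.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:acyclic}]
Given $x$ and $\eps$, take $g\colon X'\to X$ from Theorem~\ref{thm:unif}. By Lemma~\ref{lem:chart}, $g^*$ kills $\rH^{>0}(X,\cO^{++})$. Now apply Lemma~\ref{lem:trace}.
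\end{proof}

To globalize we use a theorem of Kiehl \cite[Satz 5.1]{Kie67}, see also \cite[\S2.11]{Zav}. It says that if $A$ is topologically of finite type over $\cO_C$, then every submodule of a finitely generated $A$-module is almost finitely generated. As $\fm^2=\fm$, it follows that almost finitely generated $A$-modules are closed under subquotients and extensions. Moreover, a module $M$ belongs to this class as soon as $\eps M$ does for every $\eps\in\fm$.

The following is a case of the almost proper mapping theorem of \cite{Zav}. We include the short argument.

\begin{lemma}\label{lem:proper}
Let $\fX'\to\Spf A$ be proper. Let $\cF=\varinjlim\cF_\lambda$ be a filtered colimit of coherent sheaves on $\fX'$, whose sections over every affine open are almost finitely generated. Then every $\rH^k(\fX',\cF)$ is almost finitely generated over $A$.
\end{lemma}

\begin{proof}
We use descending induction on $k$, for all such $\cF$ at once. The groups vanish for large $k$, as one sees from a finite affine cover.

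Given $\eps\in\fm$, choose $\lambda$ such that $\eps$ kills the cokernel of $\cF_\lambda\to\cF$. Let $\mathcal K$ and $\mathcal I$ be the kernel and image of this map. The sheaf $\mathcal K=\varinjlim_\mu\ker(\cF_\lambda\to\cF_\mu)$ satisfies the hypotheses of the lemma, by Kiehl's theorem. The exact sequence
\[
\rH^k(\cF_\lambda)\to\rH^k(\mathcal I)\to\rH^{k+1}(\mathcal K)
\]
shows that $\rH^k(\mathcal I)$ is almost finitely generated. Its image in $\rH^k(\cF)$ contains $\eps\rH^k(\cF)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a formal scheme $\fX'$ put $\cR^k_{\fX'}=\mathrm R^k\!\spe_*\cO^+$. By \eqref{eq:colim}, this is the filtered colimit of the coherent sheaves $\mathrm R^k\pi_*\cO$, where $\pi$ runs over the admissible blow-ups of $\fX'$. Its sections over an affine open $\fU$ are $\rH^k(\fU_\eta,\cO^+)$.

We prove (1) by induction on $i$, for all affine models with smooth generic fibre simultaneously. Since $X$ is reduced, $\cO^+(X)\subset\varpi^{-c}A$ for some $c$. This settles $i=0$.

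Let $i>0$ and $\eps\in\fm$. Multiplication by $\eps$ on $\cO^+$ factors through $\cO^{++}$. By Proposition~\ref{prop:acyclic}, $X$ therefore has a finite cover by quasi-compact opens, on each of which all of $\eps^2\rH^i(X,\cO^+)$ restricts to zero. Choose an admissible blow-up $\fX'\to\Spf A$ on which this cover comes from an open cover. Then
\[
\eps^2\rH^i(X,\cO^+)\subset\ker\big(\rH^i(X,\cO^+)\to\rH^0(\fX',\cR^i_{\fX'})\big).
\]
By the Leray spectral sequence, this kernel is filtered by subquotients of the modules $\rH^k(\fX',\cR^{i-k}_{\fX'})$ with $1\le k\le i$. These are almost finitely generated, by the induction hypothesis and Lemma~\ref{lem:proper}. Since $\eps$ was arbitrary, (1) follows.

For (2), any formal model $\fX$ of the proper space $X$ is proper over $\cO_C$ \cite{Tem00}. By (1) and Lemma~\ref{lem:proper}, all the modules $\rH^k(\fX,\cR^l_\fX)$ are almost finitely generated. The Leray spectral sequence finishes the proof.
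\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:DB}]
We may replace $\cO^+$ by $\cO^{++}$, since $\fm$ kills their quotient. We omit the superscript for analytification.

Let $f\colon Y'\to Y$ be a morphism of proper varieties which is an isomorphism outside a closed subset $Z\subset Y$, and put $Z'=f^{-1}(Z)$. Comparing stalks by \eqref{eq:BC} gives an exact triangle
\[
\bR\Gamma(Y,\cQ)\to\bR\Gamma(Y',\cQ)\oplus\bR\Gamma(Z,\cQ)\to\bR\Gamma(Z',\cQ).
\]
A cubical hyperresolution $X_\bullet\to X$ is a finite diagram of smooth proper varieties built from such squares \cite{GNA02}. Thus $\bR\Gamma(X,\cQ)=\bR\Gamma(X_\bullet,\cQ)$. It follows that the two maps
\begin{align*}
\bR\Gamma(X,\cO^{++})&\to\bR\Gamma(X_\bullet,\cO^{++}),\\
\bR\Gamma(X,\cO)&\to\bR\Gamma(X_\bullet,\cO)=\bR\Gamma(X,\underline\Omega^0_X)
\end{align*}
have the same cone $K$. Here we used GAGA in the second line.

The cohomology of $\bR\Gamma(X_\bullet,\cO^{++})$ is almost finitely generated by Theorem~\ref{thm:main}. The complex $K$ consists of $C$-vector spaces, so its derived reduction modulo $p$ is zero. This gives the first assertion. The second holds because a nonzero $C$-vector space is never almost finitely generated over $\cO_C$.
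\end{proof}

\section{Examples and counterexamples}

Almost finiteness in Theorem~\ref{thm:main}(1) cannot be improved to almost vanishing.

\begin{example}\label{ex:elliptic}
Let $p\ge5$ and $0\ne a\in\fm$. Let $\fE$ be the projective Weierstrass model $y^2=x^3+a^6$, with generic fibre $E$. Let $X\subset E$ be the affinoid $\{|x|\le1\}$. The substitution $x=a^2x'$, $y=a^3y'$ gives a smooth model $\fE'$ of $E$. By Lemma~\ref{lem:chart}, $\rH^1(E,\cO^+)$ is almost isomorphic to $\rH^1(\fE',\cO)$.

The lattices $\rH^1(\fE,\cO)$ and $\rH^1(\fE',\cO)$ are dual to those generated by $dx/y$ and $a\,dx/y$. On $\fE$ we have $\cR^0=\cO$, and $\cR^1$ is killed by $\fm$ away from the cusp of the special fibre. The Leray sequence now shows that $\rH^1(X,\cO^+)$ is almost isomorphic to $\cO_C/a$.
\end{example}

Some assumption on the singularities is needed even in the affinoid case.

\begin{example}\label{ex:cusp}
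Let $X$ be the cuspidal affinoid with ring $C\langle t^2,t^3\rangle$, and let $\nu\colon\mathbb B\to X$ be its normalization by the unit disc. For every $\lambda\in C$, the function $\lambda t$ is bounded by one near the origin. Hence $\nu_*\cO^+/\cO^+$ is the skyscraper sheaf $C$ at the cusp, the map to it being the coefficient of $t$. The image of $\cO^+(\mathbb B)$ is only $\cO_C$. So $\rH^1(X,\cO^+)$ contains $C/\cO_C$, and it is not almost finitely generated over $\cO_C\langle t^2,t^3\rangle$.
\end{example}

Finally, wild covers do not preserve almost finiteness of sheaves. The same example shows the effect of Lemma~\ref{lem:move}.

\begin{example}\label{ex:kummer}
Let $C$ have characteristic zero, and let $g$ be the map $t=z^p$ on the circle $\{|z|=1\}$. A neighbourhood of the Gauss point contains an affinoid $U$ obtained by removing finitely many residue discs. For such $U$ we have $\cO^+(g^{-1}U)=\cO^+(U)[z]$. At a classical point $t_0\in U$, the values of these sections form the order $\cO_C[z]/(z^p-t_0)$, whose discriminant has absolute value $|p|^p$. The values of the whole stalk $(g_*\cO^+)_{t_0}$ form $\cO_C^p$. So $g_*\cO^+$ is not almost finitely generated near the Gauss point.

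At the Gauss point the different of $g$ is $|p|$. If we move $g$ to $t=z^p+cz$ with $|p|<|c|<1$, the residue extension remains purely inseparable of degree $p$. The different, however, becomes $|c|$, which can be taken arbitrarily close to $1$.
\end{example}

\end{document}
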